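\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Allen-Cahn equation on Lipschitz domains]{Convergence of the Allen-Cahn equation \\ with Neumann and Dirichlet boundary conditions: \\ Lipschitz domains, pinning and wetting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp interface limit of the Allen-Cahn equation up to the boundary, in every dimension and for arbitrary initial data of bounded energy. For the Neumann problem on any Lipschitz domain, the limit is an integral Brakke flow whose boundary force lies in the Clarke normal cone. This gives the right angle condition where the boundary is $C^1$, and Gibbs' pinning condition along edges. Energy can concentrate only where the boundary is $C^2$-rectifiable and mean convex. The domain may be rough at any scale, while one non-Lipschitz point can destroy the convergence. We also prove unconditional convergence for the Dirichlet problem. Data which separate the two phases lead to a Brakke flow with fixed boundary. On smooth domains, data with values between the wells lead to the contact angle law that Owen, Rubinstein and Sternberg derived formally.
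\end{abstract}

\maketitle

\section{Introduction}\label{sec:int}

The Allen-Cahn equation \cite{AC}
\begin{equation}\label{ac}
\partial_t u_\e=\Delta u_\e-\frac{W'(u_\e)}{\e^2}\quad\text{in }\Omega\times(0,\infty)
\end{equation}
describes two phases $u_\e\approx\pm1$ separated by a layer of thickness $\e$. Here $\Omega\subset\R^n$, $n\ge2$, is a bounded domain and $W$ is a double-well potential. We impose on $\partial\Omega$ either the Neumann condition $\partial_\nu u_\e=0$ or a Dirichlet condition. In both cases \eqref{ac} is a gradient flow for the total mass of the diffused surface energy
\[
\mu^t_\e:=\Big(\frac{\e|\nabla u_\e|^2}{2}+\frac{W(u_\e)}{\e}\Big)\,dx\lfloor_\Omega .
\]
Away from the boundary, $\mu_\e^t$ subconverges to an integral mean curvature flow in the sense of Brakke \cite{B}, by the work of Ilmanen \cite{I}, Soner \cite{So} and Tonegawa \cite{T}. Our subject is the behavior of the limit on $\partial\Omega$.

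For the Neumann problem, Mizuno and Tonegawa \cite{MT} obtained a Brakke flow with a generalized right angle condition on smooth strictly convex domains. Kagaya \cite{K} removed the convexity, under additional conditions on the initial data, and left the integrality on $\partial\Omega$ open. Li, Parise and Sarnataro \cite{LPS} proved this integrality for stationary solutions. These proofs rest on a boundary monotonicity formula and on a pointwise upper bound for the discrepancy $\e|\nabla u_\e|^2/2-W(u_\e)/\e$. Both require a curvature bound for $\partial\Omega$, and the viscosity approach \cite{KKR,BS,BD} also requires a regular boundary. However, non-convexity has its strongest effect at a reentrant edge or on a rough wall. There the curvature is infinite, $\nabla u_\e$ may be unbounded, and the right angle condition is false, because the interface can be pinned.

Less is known for the Dirichlet problem. Owen, Rubinstein and Sternberg \cite{ORS} found the $\Gamma$-limit of the energy and derived the limiting motion by formal asymptotics. Giga, Onoue and Takasao \cite{GOT} gave a varifold formulation, assuming among other things that the discrepancy vanishes on the boundary.

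We prove the following, for all initial data with bounded energy and values in $[-1,1]$.
\begin{enumerate}
\item On every Lipschitz domain, solutions of the Neumann problem subconverge to a Brakke flow which is integral up to the boundary. Its first variation on $\partial\Omega$ takes values in the Clarke normal cone. The domain may depend on $\e$ and oscillate at any scale, as long as it is uniformly Lipschitz (Theorems \ref{main1} and \ref{main2}).
\item The same holds, with the opposite cone, for Dirichlet data that separate the two phases along a set $\Gamma\subset\partial\Omega$. The wall then acts as an obstacle.
\item Concentration of energy on the boundary, or wetting, occurs only on the $C^2$-rectifiable part of $\partial\Omega$. The mean curvature there is nonnegative for the Neumann problem, and nonpositive off $\Gamma$ for the Dirichlet problem (Theorem \ref{main3}).
\item On a smooth domain, any smooth Dirichlet datum with values in $(-1,1)$ leads to a Brakke flow with the contact angle predicted in \cite{ORS}, globally in time and through singularities (Theorem \ref{main4}).
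\item Pinning does occur, and (1) fails on a bi-Lipschitz image of a disc which is a Lipschitz domain except at one point (Theorem \ref{main5}).
\end{enumerate}
We make no claim of uniqueness for the limit flows. We also leave open whether wetting can appear on a strictly convex wall when it is absent initially (see \cite[Section 8]{MT}).

We use no reflection and no boundary monotonicity formula for $u_\e$. The Rellich identity bounds the energy of $u_\e$ \emph{on} $\partial\Omega$, as in \cite{MT,K} for smooth domains. The main observation, Lemma \ref{lem:layer}, is that this bound forces the strip of width $R\e$ along the boundary to be asymptotically empty. Hence the energy sits at points where $u_\e$ resembles an entire solution, even if these points approach $\partial\Omega$. Since $\partial\Omega$ is itself rectifiable, no lower density bound is needed there, and a slicing argument gives the integrality.

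Several further ideas come from earlier work. The blow-up argument for the discrepancy is due to Chen \cite{C}, and the estimate near the wells follows \cite{HT,RS}. Integrality by slicing goes back to Allard \cite{A}. It was adapted to stable phase transitions by De Rosa and Pigati \cite{DP} and, at smooth Neumann boundaries, in \cite{LPS2}. The tangency of the velocity in space-time is used as in \cite{MR}. For related results on smooth domains we refer to \cite{E} for free boundary Brakke flows, and to \cite{HL,MTTW} for conditional convergence in the presence of a contact energy.

Section \ref{sec:not} fixes the notation, and Section \ref{sec:as} states the assumptions and the theorems. Section \ref{sec:rel} treats the Rellich identity and the boundary strip. We bound the discrepancy from above in Section \ref{sec:up}, show that it vanishes in Section \ref{sec:van}, and compute the boundary density in Section \ref{sec:quant}. The theorems are proved in Section \ref{sec:main}.

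\section{Notations and basic definitions}\label{sec:not}

\subsection{Basic notations}
We write $x=(x',x_n)$, and $B_r'$ is the ball of radius $r$ about $0$ in $\R^{n-1}$. The coordinate vectors are $\mathbf e_1,\dots,\mathbf e_n$. For matrices we put $A\cdot B=\sum A_{jk}B_{jk}$, and we identify a hyperplane with the orthogonal projection onto it. Convergence of measures is weak$^*$ convergence, and $\mu(\phi)=\int\phi\,d\mu$. Densities defined on a domain are extended by zero. A \emph{Lipschitz domain} is locally, after a rigid motion, the region above a Lipschitz graph. Its outer unit normal $\nu$ exists $\Ha^{n-1}$-a.e., and $\nabla^\top$ denotes the tangential gradient. Integrals over boundaries are taken with respect to $\Ha^{n-1}$.

\subsection{Varifolds}
We refer to \cite{S} for details. A Radon measure $\mu$ is \emph{rectifiable} if $\mu=\vartheta\Ha^{n-1}\lfloor_M$ with $M$ countably $(n-1)$-rectifiable, and \emph{integral} if moreover $\vartheta$ is integer valued. At $\mu$-a.e.\ $x$, the blow-ups of a rectifiable $\mu$ converge to $\vartheta(x)\Ha^{n-1}\lfloor_{P(x)}$, where $P(x)$ is the tangent plane. The associated varifold $V$ has weight $\|V\|=\mu$ and first variation $\delta V(Y)=\int P\cdot\nabla Y\,d\mu$. If $\delta V$ is a measure, then $-d\delta V/d\|V\|$ is the generalized mean curvature vector.

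We will use Menne's theorem \cite[Theorem 1]{Me}. \emph{If $V$ is integral and $\delta V$ is a Radon measure, then $\|V\|$-almost all of $\R^n$ is covered by countably many $C^2$ hypersurfaces, and on each of them the classical and the generalized mean curvature vectors agree $\|V\|$-a.e.}

\section{Assumptions and main results}\label{sec:as}

\subsection{Assumptions and previous results}
Let $W\in C^3(\R)$ satisfy:
\begin{itemize}
\item[(W1)] $W(\pm1)=0$ and $W>0$ elsewhere;
\item[(W2)] $W'>0$ on $(-1,\gamma)$ and $W'<0$ on $(\gamma,1)$, for some $\gamma\in(-1,1)$;
\item[(W3)] $W''(s)\ge\beta>0$ for $\alpha\le|s|\le1$, for some $\alpha\in(0,1)$.
\end{itemize}
Then $W(s)$ is comparable to $(1-s^2)^2$ on $[-1,1]$, and $|W'(s)|\le C(1-s^2)$ there. Put
\[
\sigma:=\int_{-1}^1\sqrt{2W},\qquad \Phi(s):=\int_{-1}^s\sqrt{2W}-\frac\sigma2 .
\]

Let $\e_i\to0$. Let $\Omega$ and $\Omega_i$ be bounded Lipschitz domains such that, for some $L$:
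\begin{itemize}
\item[($\Omega$1)] each point of $\partial\Omega$ has a neighborhood in which, after a rigid motion, $\Omega=\{x_n>\varphi(x')\}$ and $\Omega_i=\{x_n>\varphi_i(x')\}$ for large $i$, where $\operatorname{Lip}\varphi_i\le L$ and $\varphi_i\to\varphi$ uniformly;
\item[($\Omega$2)] each neighborhood of $\partial\Omega$ contains $\Omega_i\triangle\Omega$ for large $i$.
\end{itemize}
The basic example is $\Omega_i=\Omega$. After discarding finitely many $i$, the quantities $|\Omega_i|$ and $\Ha^{n-1}(\partial\Omega_i)$ are bounded, and $|B_r(x)\setminus\Omega_i|\ge cr^n$ for $x\in\partial\Omega_i$ and small $r$. Gluing the downward directions of the charts by a partition of unity, we obtain $X\in C_c^\infty(\R^n;\R^n)$ with
\begin{equation}\label{transv}
\langle X,\nu_i\rangle\ge1\ \text{ a.e.\ on }\partial\Omega_i,\qquad \langle X,\nu\rangle\ge1\ \text{ a.e.\ on }\partial\Omega .
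\end{equation}
For $x\in\partial\Omega$, let $N_{r,j}(x)$ be the closed convex cone generated by the normals $\nu_i(y)$ with $i\ge j$ and $y\in\partial\Omega_i\cap B_r(x)$. Define
\[
N(x):=\bigcap_{r>0,\ j\ge1}N_{r,j}(x).
\]
If $\Omega_i=\Omega$, this is the Clarke normal cone.

The initial data are arbitrary functions $u_{i,0}\in H^1(\Omega_i)$ with
\begin{equation}\label{data}
|u_{i,0}|\le1,\qquad \int_{\Omega_i}\frac{\e_i|\nabla u_{i,0}|^2}{2}+\frac{W(u_{i,0})}{\e_i}\,dx\le E_0 .
\end{equation}
Let $u_i$ be the weak solution of \eqref{ac} in $\Omega_i$, with $\e=\e_i$ and one of the following conditions.
\begin{itemize}
\item[(N)] $\partial_\nu u_i=0$ on $\partial\Omega_i$.
\item[(D1)] $u_i=u_{i,0}=g_i$ on $\partial\Omega_i$, where $g_i\in H^1(\partial\Omega_i)$ and
\[
\int_{\partial\Omega_i}\frac{\e_i|\nabla^\top g_i|^2}{2}+\frac{W(g_i)}{\e_i}\le E_0 .
\]
After passing to a subsequence, these boundary energies converge as measures. We denote the support of the limit by $\Gamma$.
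\item[(D2)] $\Omega_i=\Omega$ is smooth, and $u_i=u_{i,0}=g$ on $\partial\Omega$ with a fixed $g\in C^\infty(\partial\Omega;(-1,1))$.
\end{itemize}
In (D1) the reader may think of a transition from $-1$ to $1$ across a given hypersurface $\Gamma$ of $\partial\Omega$. We write
\[
e_i:=\frac{\e_i|\nabla u_i|^2}{2}+\frac{W(u_i)}{\e_i},\qquad
\xi_i:=\frac{\e_i|\nabla u_i|^2}{2}-\frac{W(u_i)}{\e_i},\qquad
D_i(t):=\int_{\Omega_i}\e_i(\partial_tu_i)^2\,dx,
\]
and $\mu_i^t:=e_i(\cdot,t)\,dx\lfloor_{\Omega_i}$. By standard theory, $|u_i|\le1$, $u_i\in C([0,\infty);H^1)$ and $\partial_tu_i\in L^2_{\rm loc}((0,\infty);H^1)$. Testing \eqref{ac} with $\e_i\phi\,\partial_tu_i$ gives, for $\phi\in C^1(\R^n\times[0,\infty))$,
\begin{equation}\label{local}
\mu_i^t(\phi)\Big|_{t=t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_{\Omega_i}e_i\,\partial_t\phi-\e_i\phi(\partial_tu_i)^2-\e_i\partial_tu_i\langle\nabla u_i,\nabla\phi\rangle\,dx\,dt .
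\end{equation}
In particular $\mu_i^t(\R^n)\le E_0$ and $\int_0^\infty D_i\,dt\le E_0$. Parabolic estimates at scale $\e_i$ give, for $t\ge\e_i^2$,
\begin{equation}\label{C2}
\e_i|\nabla u_i|+\e_i^2|\nabla^2u_i|\le C
\end{equation}
on $\{\dist(\cdot,\partial\Omega_i)\ge\e_i\}$. In case (D2), \eqref{C2} holds on all of $\overline\Omega$.

\begin{pro}\label{pro:known}
Along a subsequence, which we fix from now on, the following hold.
\begin{enumerate}
\item For every $t\ge0$, $\mu_i^t$ converges to a measure $\mu^t$ supported in $\overline\Omega$.
\item For every $t\ge0$, $u_i(\cdot,t)\to u^t\in BV(\Omega;\{\pm1\})$ in $L^1_{\rm loc}(\Omega)$. Moreover $\frac\sigma2|Du^t|\le\mu^t$ and $\|u^t-u^s\|_{L^1}\le C|t-s|^{1/2}$.
\item For a.e.\ $t>0$, the measure $\sigma^{-1}\mu^t\lfloor_\Omega$ is integral.
\end{enumerate}
\end{pro}

For $0\le\phi\in C_c^2(\R^n)$, \eqref{local} shows that $\mu_i^t(\phi)-C(\phi)t$ is nonincreasing. This gives (1) as in \cite[Proposition 5.2]{MT}. Item (2) follows from $|\nabla\Phi(u_i)|\le e_i$ and $|\partial_t\Phi(u_i)|^2\le2\e_ie_i(\partial_tu_i)^2$. Item (3) is Tonegawa's interior theorem \cite{T}, applied on balls compactly contained in $\Omega$. It requires only bounds on $|u_i|$, on the energy and on the dissipation.

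\subsection{Main results}

\begin{thm}\label{main1}
Assume {\rm(N)}, {\rm(D1)} or {\rm(D2)}. Then $\int_0^T\int_{\Omega_i}|\xi_i|\,dx\,dt\to0$ for every $T$, and $\mu^t$ is rectifiable on $\R^n$ for a.e.\ $t$. The generalized mean curvature vector $h$ of $\mu^t$ in $\Omega$ satisfies $\int_0^\infty\int_\Omega|h|^2d\mu^tdt\le E_0$. For all $0\le t_1<t_2$ and all nonnegative $\phi\in C^1(\R^n\times[0,\infty))$,
\begin{equation}\label{brakke}
\mu^t(\phi)\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\Big(\int_\Omega-\phi|h|^2+\langle\nabla\phi,h\rangle\,d\mu^t+\int_{\overline\Omega}\partial_t\phi\,d\mu^t\Big)dt .
\end{equation}
\end{thm}

No boundary condition is imposed on $\phi$. The next theorem identifies the behavior at the wall.

\begin{thm}\label{main2}
Assume {\rm(N)} or {\rm(D1)}, and let $V^t$ be the varifold with $\|V^t\|=\mu^t$. For a.e.\ $t$ the following hold.
\begin{itemize}
\item[(A1)] $\sigma^{-1}V^t$ is an integral varifold in $\R^n$.
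\item[(A2)] $\delta V^t=-h\,\mu^t\lfloor_\Omega+\bb^t$, where $\bb^t$ is a vector measure on $\partial\Omega$. Moreover,
\[
\int_0^T|\bb^t|(\partial\Omega)^2\,dt\le C(1+T).
\]
\item[(A3)] In case {\rm(N)}, $\frac{d\bb^t}{d|\bb^t|}(x)\in N(x)$ for $|\bb^t|$-a.e.\ $x$. In case {\rm(D1)}, $\frac{d\bb^t}{d|\bb^t|}(x)\in-N(x)$ for $|\bb^t|$-a.e.\ $x\notin\Gamma$.
\end{itemize}
\end{thm}

\begin{rk}
Consider (N) with $\Omega_i=\Omega$. Where $\partial\Omega$ is $C^1$, the cone $N(x)$ is the ray through $\nu(x)$, and (A3) is the right angle condition. Thus the results of \cite{MT,K} are contained in Theorems \ref{main1} and \ref{main2}. On an edge, $N(x)$ is generated by the normals of the two faces. For a smooth interface ending along a reentrant edge, (A3) says that it makes an angle of at least $\pi/2$ with both faces. This is Gibbs' condition for a pinned contact line.
\end{rk}

Let $\Sigma\subset\partial\Omega$ be a maximal subset, up to $\Ha^{n-1}$-null sets, that can be covered by countably many $C^2$ hypersurfaces. At almost every point of $\Sigma$, these hypersurfaces have a common mean curvature vector $-H\nu$. This defines $H$ on $\Sigma$, with $H>0$ when $\Omega$ is a ball.

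\begin{thm}\label{main3}
For a.e.\ $t$, the measure $\mu^t\lfloor_{\partial\Omega}$ is carried by $\{x\in\Sigma:H\ge0\}$ in case {\rm(N)}, and by $\Gamma\cup\{x\in\Sigma:H\le0\}$ in case {\rm(D1)}.

Suppose in case {\rm(D1)} that $\Omega_i=\Omega$ is $C^2$ with $H>0$ and that $\Ha^{n-1}(\Gamma)=0$. Then, for a.e.\ $t$, $\mu^t(\partial\Omega)=0$ and $\bb^t$ is supported in $\Gamma$. Hence $\sigma^{-1}\mu^t$ is an integral Brakke flow in $\R^n\setminus\Gamma$.
\end{thm}

\begin{rk}
In case (N), wetting does occur in a ball \cite{MNW}. By Theorem \ref{main3}, it is absent for a.e.\ $t$ and all initial data if $\partial\Omega$ meets every $C^2$ hypersurface in a null set. In case (D1), suppose that $\Omega_i=\Omega$ and $g_i\to g$ in $L^1(\partial\Omega)$. The lower bound of \cite{ORS}, obtained from the divergence theorem for $\Phi(u_i)$, gives $\mu^t\ge\frac\sigma2|u^t-g|\,\Ha^{n-1}\lfloor_{\partial\Omega}$. So in the mean convex case $u^t$ has trace $g$ for a.e.\ $t$, and the interface keeps its boundary.
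\end{rk}

\begin{thm}\label{main4}
Assume {\rm(D2)}. For a.e.\ $t$ there is a varifold $V^t$ such that $\sigma^{-1}V^t$ is integral in $\R^n$ and
\begin{equation}\label{decomp}
\mu^t=\|V^t\|+\Big(\frac\sigma2-\chi^t\,\Phi(g)\Big)\Ha^{n-1}\lfloor_{\partial\Omega},\qquad \chi^t:=(-1)^{\theta^t}\bar u^t .
\end{equation}
Here $\bar u^t$ is the trace of $u^t$ and $\theta^t$ is the density of $\sigma^{-1}\|V^t\|$. For every $Y\in C^1(\R^n;\R^n)$ tangent to $\partial\Omega$,
\begin{equation}\label{young}
\delta V^t(Y)-\int_{\partial\Omega}\chi^t\dv_{\partial\Omega}\big(\Phi(g)Y\big)=-\int_\Omega\langle h,Y\rangle\,d\|V^t\| .
\end{equation}
\end{thm}

Identity \eqref{young} is a contact angle condition for varifolds in the sense of \cite{KT}. For a smooth interface it says that the angle $\Theta$, measured in the phase $+1$, satisfies $\cos\Theta=2\Phi(g)/\sigma$. This is the law of \cite{ORS}.

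The last theorem shows that the cone in (A3) and the Lipschitz assumption are both needed.

\begin{thm}\label{main5}
Let $n=2$ and consider {\rm(N)}.
\begin{enumerate}
\item Let $S$ be a diagonal of a simple polygon $\Omega$ which makes an angle in $[\pi/2,\pi)$ with each of the four adjacent sides. Then there are initial data with $\mu^t=\sigma\Ha^1\lfloor_S$ for all $t\ge0$. The same holds for every chord $S$ of a disc $\Omega$, with suitable $\Omega_i$ satisfying {\rm($\Omega$1)} and {\rm($\Omega$2)}.
\item There is a bi-Lipschitz image $U$ of a disc, which is a Lipschitz domain near every boundary point except $0$, with the following property. For every $m>0$ there are $\e_i\to0$ and data on $U$ satisfying \eqref{data} such that $\mu_i^t\to m\delta_0$ for all $t\ge0$.
\end{enumerate}
\end{thm}

\section{The Rellich identity and the boundary strip}\label{sec:rel}

We omit the index $i$ inside proofs when no confusion can arise. Define the stress tensor
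\[
\T_i:=e_iI-\e_i\nabla u_i\otimes\nabla u_i .
\]

\begin{lem}\label{lem:rellich}
For a.e.\ $t>0$, $\nabla u_i$ has boundary values in $L^2(\partial\Omega_i)$, and for all $Y\in C^1(\R^n;\R^n)$,
\begin{equation}\label{rellich}
\int_{\Omega_i}\T_i\cdot\nabla Y\,dx=\int_{\Omega_i}\e_i\partial_tu_i\langle\nabla u_i,Y\rangle\,dx+\int_{\partial\Omega_i}\langle\T_i\nu_i,Y\rangle .
\end{equation}
With $e_i^\top:=\e_i|\nabla^\top u_i|^2/2+W(u_i)/\e_i$, we have
\begin{equation}\label{Tnu}
\T_i\nu_i=\Big(e_i^\top-\frac{\e_i}2(\partial_\nu u_i)^2\Big)\nu_i-\e_i\partial_\nu u_i\,\nabla^\top u_i .
\end{equation}
\end{lem}

\begin{proof}
For a.e.\ $t$ we have $\Delta u\in L^2(\Omega_i)$. Write $u=w+v$, where $w\in H^2_{\rm loc}(\R^n)$ is the Newtonian potential of $\Delta u$. Then $v$ is harmonic, and it has either Neumann data in $L^2(\partial\Omega_i)$ or Dirichlet data in $H^1(\partial\Omega_i)$. By the theorems of Jerison and Kenig \cite{JK} and Verchota \cite{V}, the nontangential maximal function of $\nabla v$ belongs to $L^2(\partial\Omega_i)$. Moreover, $\nabla v$ has nontangential limits a.e., whose components are $\partial_\nu v$ and $\nabla^\top v$.

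In the interior, \eqref{ac} gives $\dv\T=-\e\,\partial_tu\,\nabla u$. We apply the divergence theorem to $\T Y$ on the smooth interior approximations of $\Omega_i$ from \cite[Theorem 1.12]{V}, and pass to the limit by dominated convergence. This gives \eqref{rellich}. Formula \eqref{Tnu} follows from the definition of $\T_i$.
\end{proof}

\begin{lem}\label{lem:bdry}
In cases {\rm(N)} and {\rm(D1)}, $\int_{\partial\Omega_i}e_i\le C(1+D_i(t)^{1/2})$ for a.e.\ $t$.
\end{lem}

\begin{proof}
By \eqref{rellich} and the Cauchy-Schwarz inequality, $|\int_{\partial\Omega_i}\langle\T\nu,X\rangle|\le C(1+D_i^{1/2})$. In case (N), \eqref{transv} and \eqref{Tnu} give $\langle\T\nu,X\rangle\ge e$. In case (D1) they give $-\langle\T\nu,X\rangle\ge\e(\partial_\nu u)^2/4-Ce^\top$, and $\int_{\partial\Omega_i}e^\top\le E_0$ by assumption.
\end{proof}

We call $t>0$ \emph{good} if Lemmas \ref{lem:rellich} and \ref{lem:bdry} hold at $t$ for all $i$, Proposition \ref{pro:known}(3) holds at $t$, and $\liminf_iD_i(t)<\infty$. By Fatou's lemma almost every $t$ is good. \emph{Until the end of Section \ref{sec:quant}, we fix a good time $t$ and an arbitrary subsequence along which $D_i(t)\le\Lambda$.} We drop $t$ from the notation, so that $\mu=\mu^t$. Constants may depend on $\Lambda$.

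\begin{lem}\label{lem:layer}
In cases {\rm(N)} and {\rm(D1)}, for every $R>0$,
\[
\mu_i\big(\{\dist(\cdot,\partial\Omega_i)<R\e_i\}\big)\le C_R\sqrt{\e_i}.
\]
\end{lem}

\begin{proof}
Choose $K>0$ such that $\frac K2(1-s^2)+sW'(s)\ge W(s)$ on $[-1,1]$. Let $G$ be the bounded solution of
\[
-\e^2\Delta G+KG=K\,\mathbf 1_{\R^n\setminus\Omega_i}\quad\text{in }\R^n .
\]
Then $G\in W^{2,p}_{\rm loc}$ for all $p<\infty$. It is the convolution of $\mathbf 1_{\R^n\setminus\Omega_i}$ with $\e^{-n}\mathcal K(\cdot/\e)$, where the Bessel kernel $\mathcal K$ is positive and radially decreasing, $\int\mathcal K=1$ and $\nabla\mathcal K\in L^1$. Hence $0\le G\le1$ and $\e|\nabla G|\le C$. Since $|B_\e(y)\setminus\Omega_i|\ge c\e^n$ for $y\in\partial\Omega_i$, we also have $G\ge c_R>0$ on the strip in question.

Test \eqref{ac} with $\e Gu$ and put $w=1-u^2$. Since $\e^2\Delta G=KG$ in $\Omega_i$,
\[
\int_{\Omega_i}\e u\langle\nabla u,\nabla G\rangle=-\frac\e2\int_{\Omega_i}\langle\nabla w,\nabla G\rangle=\frac K{2\e}\int_{\Omega_i}wG-\frac\e2\int_{\partial\Omega_i}w\,\partial_\nu G .
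\]
Therefore
\[
\int_{\Omega_i}G\Big(\e|\nabla u|^2+\frac{\frac K2w+uW'(u)}{\e}\Big)
=-\int_{\Omega_i}\e Gu\,\partial_tu+\int_{\partial\Omega_i}\Big(\e Gu\,\partial_\nu u+\frac\e2w\,\partial_\nu G\Big).
\]
The left hand side is at least $\int Ge$. The boundary integrand is at most $\e|\partial_\nu u|+C\sqrt{W(u)}\le C\sqrt{\e e}$. By the Cauchy-Schwarz inequality and Lemma \ref{lem:bdry}, the right hand side is at most $C\sqrt\e$.
\end{proof}

In case (D2) the strip is not empty. Indeed, \eqref{C2} and $\max|g|<1$ give $W(u_i)\ge c$ within distance $c\e_i$ of $\partial\Omega$, so that
\begin{equation}\label{lowerD2}
\mu\ge c\,\Ha^{n-1}\lfloor_{\partial\Omega}\quad\text{in case (D2)}.
\end{equation}

\section{Upper bound for the discrepancy}\label{sec:up}

Fix $\delta_0>0$ with $1-\delta_0>\max\{\alpha,|\gamma|\}$. In case (D2) we also require $1-\delta_0>\max|g|$.

\begin{lem}\label{lem:tail}
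For $0<\delta<\delta_0$ and $0\le\phi\in C_c^1(\R^n)$,
\[
\limsup_{i\to\infty}\int_{\{|u_i|\ge1-\delta\}}\phi\,e_i\,dx\le C\delta\,\mu(\phi).
\]
\end{lem}

\begin{proof}
Let $\zeta$ be the continuous function which equals $W'$ for $1-\delta\le|s|\le1$, vanishes at $\gamma$, and is affine on the two remaining intervals. Then $\zeta W'\ge0$ and $|\zeta|\le C\sqrt W$ on $[-1,1]$. Also $|\zeta|+|\zeta'|\le C\delta$ for $|s|<1-\delta$. Testing \eqref{ac} with $\e\phi\zeta(u)$ gives
\[
\int_{\Omega_i}\phi\Big(\e\zeta'(u)|\nabla u|^2+\frac{\zeta(u)W'(u)}\e\Big)
=-\int_{\Omega_i}\e\zeta(u)\big(\phi\,\partial_tu+\langle\nabla u,\nabla\phi\rangle\big)+\int_{\partial\Omega_i}\e\phi\zeta(u)\,\partial_\nu u .
\]
Since $|\zeta(u)|\le C\sqrt{\e e}$, the first term on the right is $O(\e)$. In cases (N) and (D1) the second is also $O(\e)$, by Lemma \ref{lem:bdry}. In case (D2) it is at most $C\delta\mu(\phi)$, by \eqref{C2} and \eqref{lowerD2}. The integrand on the left is at least $c\phi e$ where $|u|\ge1-\delta$, by (W3), and at least $-C\delta\phi e$ elsewhere.
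\end{proof}

Modica's inequality \cite{Mo} states that an entire solution of $\Delta v=W'(v)$ with $|v|\le1$ satisfies $|\nabla v|^2\le2W(v)$. In case (D2) we need a version for half-spaces (compare \cite{FV}).

\begin{lem}\label{lem:half}
The same inequality holds for a solution in $\{x_n\ge0\}$ which satisfies $|v|\le1$ and is constant on $\{x_n=0\}$.
\end{lem}

\begin{proof}
By Schauder estimates $v$ is bounded in $C^{3,1/2}$. Put $F=|\nabla v|^2/2-W(v)$ and suppose that $\sup F>0$. By Modica's inequality and compactness, $\limsup_{x_n\to\infty}F\le0$. After horizontal translations and a passage to the limit, we may therefore assume that the supremum is attained.

We have $\nabla F=\nabla^2v\nabla v-W'(v)\nabla v$ and $\Delta F=|\nabla^2v|^2-W'(v)^2$. Hence
\[
|\nabla v|^2\Delta F\ge2W'(v)\langle\nabla v,\nabla F\rangle .
\]
On the boundary, $\partial_nF=\partial_nv\,(\partial_n^2v-W'(v))=0$. Since $\nabla v\neq0$ where $F>0$, the strong maximum principle and Hopf's lemma show that $F$ is a positive constant. This contradicts the behavior as $x_n\to\infty$.
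\end{proof}

\begin{pro}\label{pro:plus}
$\int_{\Omega_i}\xi_i^+\,dx\to0$.
\end{pro}

\begin{proof}
Let $\eta>0$. We claim that there is $R$ such that, for large $i$, we have $\e_i\xi_i(x)\le\eta$ at every $x\in\Omega_i$ which satisfies
\begin{equation}\label{goodpt}
\e_i^{4-n}\int_{B_{R\e_i}(x)\cap\Omega_i}(\partial_tu_i)^2\le\frac1R
\end{equation}
and, in cases (N) and (D1), $\dist(x,\partial\Omega_i)\ge(R+1)\e_i$.

Otherwise there are counterexamples with $R\to\infty$ and $i\to\infty$. By \eqref{C2} and \eqref{goodpt}, the functions $u_i(x+\e_i\,\cdot)$ subconverge in $C^1_{\rm loc}$ to a solution of $\Delta v=W'(v)$ with $|\nabla v(0)|^2/2-W(v(0))\ge\eta$. This solution is entire or, in case (D2), possibly defined on a half-space with constant boundary values. Both alternatives are impossible, and the claim follows.

By Fubini's theorem, the set where \eqref{goodpt} fails has volume at most $C_R\e_i^3$. By \eqref{C2} and Lemma \ref{lem:layer}, the points not covered by the claim therefore carry energy $o(1)$. At the other points with $|u_i|<1-\delta$, we have $\xi_i\le\eta/\e_i\le C\eta\delta^{-2}e_i$. Together with Lemma \ref{lem:tail}, this gives $\limsup\int\xi_i^+\le C(\delta+\eta\delta^{-2})$. Let $\eta\to0$ and then $\delta\to0$.
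\end{proof}

\section{Vanishing of the discrepancy}\label{sec:van}

Pass to a further subsequence such that $\e_i\nabla u_i\otimes\nabla u_i\,dx\to Q\mu$, where $Q$ is a field of nonnegative symmetric matrices. Since $\e_i|\nabla u_i|^2=e_i+\xi_i$, Proposition \ref{pro:plus} gives
\begin{equation}\label{Q}
\tr Q\le1,\qquad|\xi_i|\,dx\to(1-\tr Q)\mu,\qquad\T_i\,dx\to\T:=(I-Q)\mu .
\end{equation}
In particular $\T\ge0$.

We call every $C^1$ vector field \emph{admissible} in cases (N) and (D1), and only those tangent to $\partial\Omega$ in case (D2). By \eqref{rellich}, \eqref{Tnu}, Lemma \ref{lem:bdry} and \eqref{C2}, there are measures $\omega_i$ of bounded mass such that
\begin{equation}\label{omega}
\Big|\int\T_i\cdot\nabla Y\,dx\Big|\le\int|Y|\,d\omega_i\quad\text{for admissible }Y.
\end{equation}
We may assume that $\omega_i\to\omega$.

\begin{lem}\label{lem:div}
$\dv\T$ is a finite measure on $\R^n$.
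\end{lem}

\begin{proof}
Only case (D2) needs an argument. Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$, and extend $\nu$ by $-\nabla d$. Put $\psi_s=\psi(d/s)$, where $\psi$ is smooth and nonincreasing, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$.

The field $Y=\psi_sd\,\nabla d$ is admissible. As $s\to0$, it tends to $0$ uniformly on $\overline\Omega$, and $\nabla Y\to\mathbf 1_{\partial\Omega}\,\nu\otimes\nu$ pointwise and boundedly there. Hence $\int_{\partial\Omega}\nu\otimes\nu\cdot d\T=0$. Since $\T\ge0$, it follows that $\T\nu=0$ on $\partial\Omega$.

For $\phi\in C^1$ supported near $\partial\Omega$, write
\[
\int\nabla(\phi\nu)\cdot d\T=\int\nabla\big((1-\psi_s)\phi\nu\big)\cdot d\T+\int\psi_s\nabla(\phi\nu)\cdot d\T+\int\phi\,\frac{|\psi'(d/s)|}s\,\nu\otimes\nu\cdot d\T .
\]
The first term is bounded by $C\sup|\phi|$, by \eqref{omega}. The second tends to $\int_{\partial\Omega}\phi\,\nabla\nu\cdot d\T$ as $s\to0$. The third is the integral of $\phi$ against a nonnegative measure. The masses of these measures are bounded, as we see by taking $\phi=1$ near $\partial\Omega$. Hence the left hand side is bounded by $C\sup|\phi|$. Every vector field is the sum of an admissible field and a field $\phi\nu$, so the lemma follows.
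\end{proof}

The next lemma will be used both in space and in space-time.

\begin{lem}\label{lem:tan}
Let $\lambda$ be a Radon measure on an open subset of $\R^m$, and let $S$ be a countably $(m-1)$-rectifiable set with $\lambda\lfloor_S\ll\Ha^{m-1}$. If $F\in L^1_{\rm loc}(\lambda;\R^m)$ and $\dv(F\lambda)$ is a Radon measure, then $F(x)$ is tangent to $S$ for $\lambda$-a.e.\ $x\in S$.
\end{lem}

\begin{proof}
For $\lambda$-a.e.\ $x\in S$, the measure $\lambda\lfloor_S$ has a tangent plane $P$ with positive density, $x$ is a Lebesgue point of $F$ and of $\mathbf 1_S$ with respect to $\lambda$, and
\[
|\dv(F\lambda)|(B_r(x))\le C\lambda(B_r(x))\le Cr^{m-1}\quad\text{for small }r.
\]
The blow-ups of $F\lambda$ at $x$ converge to a positive multiple of $F(x)\Ha^{m-1}\lfloor_P$, and their divergences have local mass $O(r)$. So the limit is divergence free, which means that $F(x)\in P$.
\end{proof}

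\begin{pro}\label{pro:van}
The measure $\mu$ is rectifiable. If $P$ denotes its tangent plane, then $Q=I-P$, $\T_i\,dx\to P\mu$ and $\int|\xi_i|\,dx\to0$.
\end{pro}

\begin{proof}
For $\mu$-a.e.\ $x$ there is $K$ such that $|\dv\T|(B_r(x))\le K\mu(B_r(x))$ for small $r$. Let $\psi$ be a nonincreasing cutoff function with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$. Put $J(r)=\int\psi(|y-x|/r)\,d\mu(y)$ and $Y(y)=\psi(|y-x|/r)(y-x)$. Since $Q\ge0$ and $\tr Q\le1$,
\[
(I-Q)\cdot\nabla Y\ge(n-1)\psi+\psi'\,\frac{|y-x|}r .
\]
Integration gives $(n-1)J-rJ'\le KrJ$, so $e^{Kr}r^{1-n}J(r)$ is nondecreasing for small $r$. Thus the upper $(n-1)$-dimensional density of $\mu$ is finite $\mu$-a.e., and $\mu\ll\Ha^{n-1}$ by \cite[Theorem 3.2]{S}. Both $\partial\Omega$ and $\mu\lfloor_\Omega$ are rectifiable, and hence so is $\mu$.

Let $\mathbf n$ be a unit normal to $P$. Lemma \ref{lem:tan}, applied to the rows of $\T$, gives $Q\mathbf n=\mathbf n$. Since $Q\ge0$ and $\tr Q\le1$, we conclude that $Q=\mathbf n\otimes\mathbf n$. The remaining assertions follow from \eqref{Q}.
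\end{proof}

The limits are determined by $\mu$. So Proposition \ref{pro:van} holds along the whole subsequence fixed in Section \ref{sec:rel}.

\section{Quantization of the density on the boundary}\label{sec:quant}

We need the following form of Allard's strong constancy lemma \cite{A}.

\begin{lem}\label{lem:const}
Let $m_j$ be bounded in $L^1(B_1')$ and converge in distributions to a constant $m$. Suppose that $\nabla m_j=\dv F_j+b_j$, where $F_j\to0$ in $L^1$ and the $b_j$ are measures of bounded mass. Then $m_j\to m$ in measure on $B'_{1/2}$.
\end{lem}

\begin{proof}
Let $\psi\in C_c^\infty(B_1')$ equal $1$ on $B'_{1/2}$. Then $\nabla(\psi m_j)=\dv(\psi F_j)+b_j'$, where the $b_j'$ have compact support and bounded mass. If $\mathcal N$ is the fundamental solution of the Laplacian in $\R^{n-1}$, then
\[
\psi m_j=\nabla^2\mathcal N*(\psi F_j)+\nabla\mathcal N*b_j' .
\]
The first term tends to $0$ in distributions. It also tends to $0$ in measure, by the weak $L^1$ estimate of Calder\'on and Zygmund. The second term is precompact in $L^1_{\rm loc}$, so it converges there to $\psi m$.
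\end{proof}

In case (D2), we pass to a subsequence such that $\e_i\partial_\nu u_i\to z$ weakly$^*$ in $L^\infty(\partial\Omega)$. We denote the trace of $u^t$ by $\bar u$.

\begin{pro}\label{pro:quant}
Write $\mu\lfloor_{\partial\Omega}=\vartheta\Ha^{n-1}\lfloor_{\partial\Omega}$. In cases {\rm(N)} and {\rm(D1)}, $\vartheta/\sigma$ is an integer a.e. In case {\rm(D2)}, at a.e.\ point there is a unique integer $k\ge0$ such that, with $\chi=(-1)^k\bar u$,
\begin{equation}\label{qD2}
\vartheta=k\sigma+\frac\sigma2-\chi\Phi(g),\qquad z=-\chi\sqrt{2W(g)} .
\end{equation}
\end{pro}

\begin{proof}
\emph{Step 1: blow-up.} For $\mu$-a.e.\ $x_0\in\partial\Omega$ the following hold.
\begin{itemize}
\item The function $\varphi$ of ($\Omega$1) is differentiable at $x_0'$, and the tangent plane $P$ of its graph is the tangent plane of $\mu$, with density $\vartheta=\vartheta(x_0)>0$.
\item $x_0$ is a Lebesgue point of $Q$ with value $I-P$, and $\omega(B_r(x_0))\le Cr^{n-1}$.
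\item In case (D2), $x_0$ is a Lebesgue point of $z$, and $u^t$ has the approximate limit $\bar u(x_0)=\pm1$ at $x_0$.
\end{itemize}
In case (D2) such points have full $\Ha^{n-1}$ measure in $\partial\Omega$, by \eqref{lowerD2}.

Take $x_0=0$ and write $P=\{y_n=\langle a,y'\rangle\}$. In case (D2) we choose coordinates with $a=0$. Put
\[
\kappa=(1+|a|^2)^{-1/2},\qquad\ell=L+1,\qquad Z=B_1'\times(-3\ell,3\ell),
\]
and fix $\delta\in(0,\delta_0)$. We rescale by $v_j(y)=u_{i_j}(r_jy)$ and $\epsilon_j=\e_{i_j}/r_j$. Let $\tilde e_j,\tilde\xi_j,\tilde\T_j$ be the quantities associated with $v_j$ and $\epsilon_j$, and let $\tilde\varphi_j$ describe the rescaled boundary. Letting first $i\to\infty$ and then $r\to0$, we can choose $r_j\to0$ and $i_j\to\infty$ such that $\epsilon_j\to0$ and:
\begin{itemize}
\item[(a)] $\tilde\varphi_j\to\langle a,\cdot\rangle$ uniformly on $B_1'$, and $\tilde e_j\,dy\to\vartheta\Ha^{n-1}\lfloor_P$;
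\item[(b)] $\int_Z|\tilde\xi_j|+|\tilde\T_j-\tilde e_jP|\to0$;
\item[(c)] $|\int\tilde\T_j\cdot\nabla Y|\le o(1)\sup|Y|$ for admissible $Y$ supported in $Z$;
\item[(d)] $\int_{Z\cap\{|v_j|\ge1-\delta\}}\tilde e_j\le C\delta$, with $C$ independent of $\delta$;
\item[(e)] in cases (N) and (D1), $\int_{Z\cap\{y_n<\tilde\varphi_j+(\ell+1)\epsilon_j\}}\tilde e_j\to0$;
\item[(f)] in case (D2), $v_j\to\bar u(0)$ in $L^1(B_1'\times(\ell,2\ell))$, and the mean of $\epsilon_j\partial_\nu v_j$ over the boundary above $B'_{1/2}$ tends to $z(0)$.
\end{itemize}
Here (b) follows from Proposition \ref{pro:van}, the choice of $x_0$, and the inequality
\[
|\T_i-e_iP|\le C\big(|\xi_i|+\e_i|\nabla u_i||P\nabla u_i|\big).
\]
Item (c) follows from \eqref{omega}, because $r^{2-n}\omega(B_{Cr})\to0$. Items (d) and (e) follow from Lemmas \ref{lem:tail} and \ref{lem:layer}.

\emph{Step 2: the energy of a vertical line.} Put
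\[
m_j(y')=\int_{\tilde\varphi_j(y')}^{2\ell}\tilde e_j(y',s)\,ds .
\]
By (a), $m_j\to\vartheta/\kappa$ in distributions, and the energy in $Z\cap\{|y_n|\ge\ell\}$ tends to $0$. Let $\eta\in C_c^\infty(-3\ell,3\ell)$ equal $1$ on $[-2\ell,2\ell]$. For $\psi\in C_c^1(B_1')$ and $l<n$, apply (c) to
\[
Y=\psi(y')\eta(y_n)\tau_l,\qquad\tau_l=\mathbf e_l+a_l\mathbf e_n\in P .
\]
In case (D2) we replace $\tau_l$ by $\mathbf e_l+\partial_l\tilde\varphi_j(y')\mathbf e_n$. This field is tangent to the boundary and converges to $\tau_l$ in $C^1$.

Where $\eta=1$ we have $P\cdot\nabla(\psi\tau_l)=\partial_l\psi$. So (b) and (c) give
\[
\Big|\int m_j\,\partial_l\psi+\langle F_{j,l},\nabla\psi\rangle\,dy'\Big|\le o(1)\sup|\psi|,
\]
where $F_{j,l}$ does not depend on $\psi$ and tends to $0$ in $L^1(B_1')$. By Lemma \ref{lem:const}, $m_j\to\vartheta/\kappa$ in measure on $B'_{1/2}$.

\emph{Step 3: good lines.} For $y'\in B'_{1/2}$ put $p(s)=v_j(y',s)$ on $I=[s_-,2\ell]$. Here $s_-=\tilde\varphi_j(y')+\ell\epsilon_j$ in cases (N) and (D1), and $s_-=\tilde\varphi_j(y')$ in case (D2). By \eqref{C2},
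\begin{equation}\label{pbound}
\epsilon_j|p'|+\epsilon_j^2|p''|\le C\quad\text{on }I .
\end{equation}
Note that $\langle(\tilde\T_j-\tilde e_jP)\mathbf e_n,\mathbf e_n\rangle=\kappa^2\tilde e_j-\epsilon_jp'^2$. By Chebyshev's inequality, for large $j$ there are sets $S_j\subset B'_{1/2}$ with $|B'_{1/2}\setminus S_j|\le C\sqrt\delta$ such that, uniformly for $y'\in S_j$,
\begin{equation}\label{line}
\int_I\tilde e_j\to\frac\vartheta\kappa,\qquad
\int_I|\epsilon_jp'^2-\kappa^2\tilde e_j|+\Big|\frac{2W(p)}{\epsilon_j}-\tilde e_j\Big|\to0,\qquad
\int_{I\cap\{|p|\ge1-\delta\}}\tilde e_j\le\sqrt\delta .
\end{equation}
We may also require that the energy of the line in $[\ell,2\ell]$ tends to $0$. In cases (N) and (D1) we require the same in $[s_-,s_-+\epsilon_j]$. In case (D2) we require $\int_\ell^{2\ell}|p-\bar u(0)|\to0$.

Fix such a line. We have $|\Phi(p)'|^2=(\epsilon_jp'^2)(2W(p)/\epsilon_j)$ and $|\Phi(p)'|\le\tilde e_j$. So \eqref{line} gives $\int_I|\Phi(p)'|\to\vartheta$ and
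\begin{equation}\label{var}
\Big|\int_{I\cap\{|p|<1-\delta\}}|\Phi(p)'|\,ds-\vartheta\Big|\le\sqrt\delta+o(1).
\end{equation}
The function $f=\epsilon_j^2p'^2-2\kappa^2W(p)$ satisfies $|f'|\le C/\epsilon_j$ by \eqref{pbound}, and $\epsilon_j^{-1}\int_I|f|\to0$ by \eqref{line}. Hence
\begin{equation}\label{supf}
\sup_I\big|\epsilon_j^2p'^2-2\kappa^2W(p)\big|\to0 .
\end{equation}
In particular, for large $j$ we have $p'\neq0$ wherever $|p|\le1-\delta$.

By \eqref{pbound}, if $|p|\le1-\delta$ at some point, then every interval of length $\epsilon_j$ in $I$ containing that point carries energy at least $c(\delta)>0$. Thus $|p|>1-\delta$ on $[\ell,2\ell]$. In cases (N) and (D1) we also obtain $|p(s_-)|>1-\delta$.

\emph{Step 4: counting.} In cases (N) and (D1), Step 3 shows that $\{|p|<1-\delta\}$ is a union of $k$ intervals, on each of which $p$ runs monotonically between $-1+\delta$ and $1-\delta$. By \eqref{var}, $k$ is bounded and $|\vartheta-k\sigma|\le C\sqrt\delta$. Since $\delta$ is arbitrary, $\vartheta/\sigma$ is an integer.

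In case (D2), $p$ starts at $g(0)+o(1)$ and runs monotonically to $\chi(1-\delta)$, where $\chi$ is the sign of $p'(s_-)$. It then makes $k$ complete transitions and ends with the sign $\bar u(0)$. Thus $\chi=(-1)^k\bar u(0)$, and \eqref{var} gives
\[
|\vartheta-\vartheta_k|\le C\sqrt\delta,\qquad\vartheta_k:=k\sigma+\frac\sigma2-(-1)^k\bar u(0)\Phi(g(0)).
\]
Since $\vartheta_{k+1}-\vartheta_k\ge\sigma-2|\Phi(g(0))|>0$, there is exactly one $k$ with $\vartheta=\vartheta_k$. For small $\delta$, all good lines have this $k$. By \eqref{supf},
\[
\epsilon_j\partial_\nu v_j=-\chi\sqrt{2W(g(0))}+o(1)
\]
at the boundary points above $S_j$. This quantity is bounded elsewhere, so (f) determines $z(0)$ up to an error $C\sqrt\delta$. Letting $\delta\to0$, we obtain \eqref{qD2}.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

We now let the time vary again, and put $d\mu=d\mu^tdt$.

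\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{pro:van}, $\mu^t$ is rectifiable for a.e.\ $t$. Its tangent plane $P(x,t)$ is measurable, since it is computed from blow-ups. For a continuous matrix field $A(x,t)$, put
\[
R_i(t)=\int|\xi_i|\,dx+\Big|\int\T_i\cdot A\,dx-\int P\cdot A\,d\mu^t\Big| .
\]
These functions are uniformly bounded on $(0,T)$. For each $\Lambda$, Proposition \ref{pro:van} gives $R_i\mathbf 1_{\{D_i\le\Lambda\}}\to0$ a.e., while $|\{D_i>\Lambda\}|\le E_0/\Lambda$. Hence $\int_0^TR_i\,dt\to0$. This proves the vanishing of the discrepancy, and also
\begin{equation}\label{stconv}
\T_i\,dx\,dt\to P\mu,\qquad\e_i\nabla u_i\otimes\nabla u_i\,dx\,dt\to(I-P)\mu .
\end{equation}

Along a subsequence,
\[
\mathbf m_i:=-\e_i\partial_tu_i\nabla u_i\,dx\,dt\to\mathbf m,\qquad\e_i(\partial_tu_i)^2dx\,dt\to\mathcal D,
\]
and $\mathcal D$ has mass at most $E_0$. For continuous compactly supported $\phi\ge0$ and $Y$, the Cauchy-Schwarz inequality and \eqref{stconv} give
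\[
|\mathbf m(\phi Y)|^2\le\mathcal D(\phi)\int\phi\,|(I-P)Y|^2d\mu .
\]
Hence $\mathbf m=h\mu$ for a vector field $h$ with $Ph=0$ and $|h|^2\mu\le\mathcal D$. We pass to the limit in \eqref{rellich}, integrated in time, with $Y$ supported in $\Omega$. This shows that, for a.e.\ $t$, $h(\cdot,t)$ is the generalized mean curvature vector of $\mu^t$ in $\Omega$.

By \eqref{local}, the space-time divergence of $(h,1)\mu$ in $\R^n\times(0,\infty)$ is the measure $-\mathcal D$. The restriction of $\mu$ to $\partial\Omega\times(0,\infty)$ is absolutely continuous with respect to $\Ha^n$. So Lemma \ref{lem:tan} gives $\langle h,\nu\rangle=0$ $\mu$-a.e.\ on this set. Since $P=\nu^\perp$ there and $Ph=0$, we obtain
\begin{equation}\label{hzero}
h=0\quad\mu\text{-a.e.\ on }\partial\Omega\times(0,\infty).
\end{equation}
Finally, $|\mathbf m_i|(\R^n\times J)\le C|J|^{1/2}$ for every interval $J$, so the restrictions of $\mathbf m_i$ to $\R^n\times(t_1,t_2)$ converge. Passing to the limit in \eqref{local}, and using $|h|^2\mu\le\mathcal D$ and \eqref{hzero}, we obtain \eqref{brakke}.
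\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(A1) follows from Propositions \ref{pro:known}(3) and \ref{pro:quant}.

Put $\bb_i^t=\T_i\nu_i\,\Ha^{n-1}\lfloor_{\partial\Omega_i}$. By Lemma \ref{lem:bdry}, the squares of the masses of $\bb_i^t$ have integral at most $C(1+T)$ over $(0,T)$. So a subsequence of $\bb_i^tdt$ converges to a measure of the form $\bb=\bb^tdt$, which is supported in $\partial\Omega\times[0,\infty)$ and obeys the same bound. Passing to the limit in \eqref{rellich}, by means of \eqref{stconv} and \eqref{hzero}, we obtain (A2).

In case (N), $\T_i\nu_i=e_i\nu_i$. Hence $\bb(\phi)\in N_{r,j}(x)$ for every $j$ and every $0\le\phi\in C_c(B_r(x)\times(0,\infty))$. By the differentiation theorem for measures, $\frac{d\bb}{d|\bb|}(x,t)\in N(x)$ for $|\bb|$-a.e.\ $(x,t)$. This is (A3).

In case (D1), the integral of $e_i^\top$ tends to $0$ near any $x\notin\Gamma$. By \eqref{Tnu}, Lemma \ref{lem:bdry} and the Cauchy-Schwarz inequality, $\T_i\nu_i+\frac{\e_i}2(\partial_\nu u_i)^2\nu_i$ tends to $0$ in $L^1$ there, locally in time. The same argument then applies with the cones $-N_{r,j}(x)$.
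\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Fix $t$ for which (A1)--(A3) hold. By Menne's theorem, $\mu^t\lfloor_{\partial\Omega}$ is carried by $\Sigma$, and $d\bb^t/d\mu^t=H\nu$ holds $\mu^t$-a.e.\ on $\Sigma$. In case (N), (A3) gives $H\nu\in N(x)$. By \eqref{transv}, $\langle X(x),\cdot\rangle\ge0$ on $N(x)$ and $\langle X,\nu\rangle>0$. Hence $H\ge0$. In case (D1) the sign is reversed off $\Gamma$.

Under the additional assumptions, it follows that $\mu^t(\partial\Omega)=0$, and $\bb^t=-\nu|\bb^t|$ off $\Gamma$. Take $0\le\phi\in C_c^1(\R^n\setminus\Gamma)$ and $Y=\phi\psi_s\nu$, with $\psi_s$ as in the proof of Lemma \ref{lem:div}. On $\overline\Omega$,
\[
P\cdot\nabla Y\ge\phi\,\frac{|\psi'(d/s)|}{s}|P\nu|^2-C\psi_s\ge-C\psi_s .
\]
So $\liminf_{s\to0}\delta V^t(Y)\ge0$. On the other hand, (A2) gives $\delta V^t(Y)\to-|\bb^t|(\phi)$. Thus $\bb^t=0$ off $\Gamma$, and \eqref{brakke} is Brakke's inequality in $\R^n\setminus\Gamma$.
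\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Fix a good time and a subsequence as in Sections \ref{sec:rel}--\ref{sec:quant}. With $k$ from Proposition \ref{pro:quant}, define
\[
\|V^t\|=\mu^t\lfloor_\Omega+k\sigma\Ha^{n-1}\lfloor_{\partial\Omega}.
\]
Then $\sigma^{-1}V^t$ is integral and \eqref{decomp} holds.

As in the proof of Theorem \ref{main1}, the measures $-\e_i\partial_tu_i\nabla u_i\,dx$ subconverge at this time to $\tilde h\mu^t$ with $P\tilde h=0$. Let $Y$ be tangent to $\partial\Omega$. Then $\langle\tilde h,Y\rangle=0$ $\mu^t$-a.e.\ on $\partial\Omega$. By \eqref{Tnu} and \eqref{qD2}, the boundary term in \eqref{rellich} converges to
\[
-\int_{\partial\Omega}z\,\langle\nabla^\top g,Y\rangle=\int_{\partial\Omega}\chi^t\langle\nabla^\top\Phi(g),Y\rangle .
\]
By Proposition \ref{pro:van} and $\int_{\partial\Omega}\dv_{\partial\Omega}Y=0$, the left hand side of \eqref{rellich} converges to
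\[
\delta V^t(Y)-\int_{\partial\Omega}\chi^t\Phi(g)\dv_{\partial\Omega}Y .
\]
This gives \eqref{young} with $\tilde h$ in place of $h$. Taking $Y$ supported in $\Omega$, we see that $\tilde h=h$ in $\Omega$.
\end{proof}

It remains to construct the examples. Let $U\subset\R^2$ be a bounded open set. A horizontal segment $S\subset U$ at height $c$, with endpoints on $\partial U$, is a \emph{neck} if near $\overline S$ we have $U=\{a(x_2)<x_1<b(x_2)\}$, where $b$ and $-a$ are Lipschitz, nondecreasing for $x_2\ge c$ and nonincreasing for $x_2\le c$.

\begin{lem}\label{lem:neck}
Let $M$ be a finite union of necks with disjoint closures. Suppose that $u^0\colon U\setminus M\to\{\pm1\}$ is locally constant and changes sign across each neck. Then there are initial data with values in $[-1,1]$ whose Neumann solutions satisfy $\mu_\e^t\to\sigma\Ha^1\lfloor_M$ as $\e\to0$, locally uniformly in $t\ge0$.
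\end{lem}

\begin{proof}
Let $q'=\sqrt{2W(q)}$ and $q(0)=0$. For small $\rho_0$, put $s=u^0|x_2-c|$ in the part $\{|x_2-c|<\rho_0\}$ of the channel around each neck, and $s=\rho_0u^0$ elsewhere. The initial data $q(s/\e)$ have energy $\sigma\Ha^1(M)+o(1)$.

We use barriers of Fife-McLeod type. Fix $T$ and $\rho<\rho_0/5$. Let $\psi$ be smooth with $0\le\psi'\le1$, equal to $s-2\rho$ on $[\rho,3\rho]$, and constant on $(-\infty,0]$ and on $[4\rho,\infty)$. Then $d=\psi(s)$ satisfies $\partial_\nu d\le0$, because the channel widens away from the neck. Put
\[
\underline u=q\Big(\frac{d-\sqrt\e\,t}\e\Big)-\e^2 .
\]
Since $q''=W'(q)$,
\[
\e^2(\partial_t-\Delta)\underline u+W'(\underline u)=-\e^{3/2}q'-\e^2W''(q)+O(\e^4)+\big[(1-|\nabla d|^2)q''-\e q'\Delta d\big].
\]
The bracket vanishes where $\rho\le s\le3\rho$, and it is exponentially small elsewhere for $t\le T$. For small $\e$ we have $\e^{-1/2}q'+W''(q)\ge\beta$, by (W3). So $\underline u$ is a subsolution, and it lies below $q(s/\e)$ at $t=0$. By comparison, $u_\e\ge1-2\e^2$ on $\{s\ge4\rho\}$ for $t\le T$. In the same way, $u_\e\le-1+2\e^2$ on $\{s\le-4\rho\}$.

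Hence each vertical segment of length $8\rho$ centered on $M$ carries energy at least $\sigma-o(1)$. The total energy is at most $\sigma\Ha^1(M)+o(1)$, and $\rho$ is arbitrary. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main5}]
(1) After a rotation, the diagonal is a neck, and Lemma \ref{lem:neck} applies. For a chord of a disc, modify the circle within distance $O(1/i)$ of each endpoint, so that it contains a short segment perpendicular to the chord and centered at that endpoint. This segment is not perpendicular to the circle, so the modification can be made with a Lipschitz constant independent of $i$. The chord is a neck of the resulting domain $\Omega_i$. Choose $\e_i$ by Lemma \ref{lem:neck} and a diagonal argument.

(2) Let
\[
U=\big((-1,1)\times(0,1)\big)\cup\bigcup_{k\ge1}\big((4^{-k},2\cdot4^{-k})\times(-4^{-k},0]\big).
\]
Its boundary is a chord-arc Jordan curve, so $U$ is a bi-Lipschitz image of a disc by Tukia's theorem \cite{Tu}. Let $M_k$ consist of $\lceil m4^k/\sigma\rceil$ horizontal cross sections in the interior of the $k$-th slot. These are necks, and $\sigma\Ha^1\lfloor_{M_k}\to m\delta_0$. By Lemma \ref{lem:neck}, we can choose $\e_k\to0$ and initial data such that $\mu_k^t$ is within $1/k$ of $\sigma\Ha^1\lfloor_{M_k}$ in the bounded Lipschitz metric for all $t\le k$. Then $\mu_k^t\to m\delta_0$ for every $t$.
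\end{proof}

\end{document}
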